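\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\si}{\sigma}

\begin{document}
\title[Approximating the spectral gap of $p$-Laplacians]{Approximating the spectral gap of $p$-Laplacians on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $1\le p\le 2$, the first non-trivial eigenvalue of the $p$-Laplacian on a weighted graph with $n$ vertices is determined by a convex optimization problem up to a factor $O((\log n)^{1-p/2})$. A function which attains this bound can be found in deterministic polynomial time. The result interpolates between the theorem of Arora/Rao/Vazirani on the Cheeger constant and the linear eigenvalue problem. It requires no bound on the vertex degree, and it extends to infinite graphs of finite measure with the entropy of the measure in place of $\log n$. We also show that the exponent is optimal for our convex problem, and we give hardness results for every $1<p<2$.
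\end{abstract}

\maketitle

\section{Introduction}

The spectral gap $\lm_p$ of the $p$-Laplacian links the two classical ways of measuring how well a graph is connected. For $p=2$ it is an eigenvalue of a matrix, and for $p=1$ it is the Cheeger constant. This paper asks how accurately $\lm_p$ can be determined between these two exponents.

On the theoretical side, the standard tools are the inequalities which go back to Cheeger \cite{Che70} and, for graphs, to Dodziuk \cite{Dod84} and Alon/Milman \cite{AM85}. They were extended to $p$-Laplacians by Amghibech \cite{Amg03} and B\"uhler/Hein \cite{BH09}. Keller/Mugnolo \cite{KM16} removed the dependence on the maximal degree by assigning suitable lengths to the edges. We refer to \cite{DTZ25} for a survey. In the normalized case these results place $\lm_p$ between multiples of $h^p$ and $h$, where $h$ is the Cheeger constant. Both orders occur, the first on paths and the second on binary trees. So, even the exact value of $h$ leaves $\lm_p$ undetermined up to a power of the number $n$ of vertices.

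On the applied side, minimizers of the Rayleigh quotient for $1\le p<2$ are used for clustering, since the associated cuts approach an optimal one as $p\to1$, see \cite{BH09,HB10}. This is also one of the motivations of \cite{KM16}. However, the minimization problem is not convex, and the numerical schemes in use are not guaranteed to come close to the global minimum. Guarantees are known at the two endpoints. The case $p=2$ is linear algebra. For $p=1$, Leighton/Rao \cite{LR99} achieved the factor $O(\log n)$ in polynomial time, and Arora/Rao/Vazirani \cite{ARV09} improved it to $O(\sqrt{\log n})$. We are not aware of a published result of this type for $1<p<2$. The method of \cite{ARV09} produces a real-valued Lipschitz function at the cost of a factor $\sqrt{\log n}$ in the edge lengths. For the $p$-energy this would amount to $(\log n)^{p/2}$, which gets worse as one approaches the linear case.

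In this paper we obtain the factor $(\log n)^{1-p/2}$. We introduce a constant $\si_p$, which is the minimum of a convex functional on positive semidefinite kernels, and prove
\[
\frac1{24}\,\si_p\le\lm_p\le128\,\bigl(1+(\log n)^{1-p/2}\bigr)\,\si_p,\qquad 1\le p\le2,
\]
for arbitrary edge weights and vertex measures. The proof yields a polynomial time algorithm. Moreover, $\log n$ can be replaced by the entropy of the vertex measure, and in this form the estimate also holds on infinite graphs.

As in \cite{KM16}, the edges receive lengths through a condition involving the conjugate exponent $p^*$. Here the lengths are derived from the kernel: the potential of every signed measure of total variation at most one has to be Lipschitz, with a constant given by the $p^*$-th root of its energy. We apply this condition to differences of heat kernels. Along the heat flow, their energy is controlled by the decay of the variance and their total variation by the decay of the entropy. For $p=1$ this gives a short proof of the bound of \cite{ARV09} which uses no chaining.

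Several ingredients have been used before. The exponent $1/p-1/2$, which governs our edge lengths, appears for finite subsets of $L^p$ in the work of Marcus/Pisier \cite{MP84} and Lee/Mendel/Naor \cite{LMN05}. Their arguments need points which actually lie in $L^p$, and optimizing over such points is the original non-convex problem. The duality between Euclidean embeddings and spectral gaps is found in \cite{SBXD06,Nao14}, and Naor \cite{Nao14} combines it with estimates for Markov chains. Controlling differences of heat kernels by increments of the entropy is a known technique for random walks, see \cite{EK10,BDKY15}.

We complement the estimate in two ways. First, the exponent $1-p/2$ cannot be lowered in the inequality above. Secondly, we deduce from hardness results for cuts that some loss is unavoidable for every $1<p<2$. There is no approximation scheme for $\lm_p$ unless $\mathrm P=\mathrm{NP}$, and the Small-Set Expansion Hypothesis excludes algorithms which find a test function within a constant factor of the optimum. Whether a different algorithm can achieve a smaller power of $\log n$ remains open.

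Section~\ref{s:setup} contains the notation and the definition of the edge lengths. In Section~\ref{s:main} we state and prove the two-sided estimate, describe the algorithm and show that the exponent is optimal. Section~\ref{s:hard} deals with hardness. The appendix writes the convex problem as an explicit semidefinite program.

\section{Set up}\label{s:setup}

\subsection{Graphs and the spectral gap}
Throughout, $X$ is a finite or countably infinite set with at least two elements. A \emph{graph} over $X$ is a symmetric function $b:X\times X\to[0,\infty)$ which vanishes on the diagonal, and $x\sim y$ means $b(x,y)>0$. For $W\subseteq X$ we put $|\partial W|_b=\sum_{x\in W,\,y\notin W}b(x,y)$. We fix a measure $m:X\to(0,\infty)$ of finite total mass. Dividing $b$ and $m$ by the same number changes none of the quotients below, so we assume $m(X)=1$. The \emph{entropy} of $m$ is
\[
H=H(m):=\sum_{x\in X}m(x)\log\frac1{m(x)}.
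\]
If $X$ has $n$ elements, then $0<H\le\log n$.

We always let $p\in[1,2]$ and $1/p+1/p^*=1$, and we set
\[
\theta:=\frac2p-1\in[0,1],\qquad\text{so that}\qquad 1-\theta=\frac2{p^*},\qquad\frac{p\theta}2=1-\frac p2 .
\]
We abbreviate $\nabla_{xy}f=f(x)-f(y)$ and denote the norm of $\ell^p(X,m)$ by $\|\cdot\|_p$. For $f\in\ell^p(X,m)$ let
\[
\En_p(f):=\frac12\sum_{x,y\in X}b(x,y)|\nabla_{xy}f|^p,\qquad D_p(f):=\min_{\gamma\in\R}\|f-\gamma\|_p^p .
\]
The \emph{Rayleigh quotient} of a non-constant $f$ and the \emph{spectral gap} are
\[
R_p(f):=\frac{\En_p(f)}{D_p(f)},\qquad\lm_p:=\inf_{\mathrm{const}\ne f\in\ell^p(X,m)}R_p(f).
\]
This is the quantity $\lm_p^{(1)}$ of \cite{KM16}. On a finite connected graph it is the first non-trivial eigenvalue of the $p$-Laplacian if $p>1$, and it is the Cheeger constant if $p=1$.

\subsection{Configurations and their metrics}
Let $\Hs$ be a real separable Hilbert space of infinite dimension with norm $\|\cdot\|$. We write $\E_{x,y}$ for the average over independent $x,y$ with law $m$. For $v:X\to\Hs$ we define $\En_p(v)$ as above, with norms in place of absolute values, and we put
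\[
\Var(v):=\tfrac12\,\E_{x,y}\|\nabla_{xy}v\|^2 .
\]
We call $v$ a \emph{configuration} if $0<\Var(v)<\infty$ and $\sum_x m(x)v(x)=0$. In this case $\Var(v)=\sum_xm(x)\|v(x)\|^2$.

For a finitely supported $\mu:X\to\R$ let $v(\mu)=\sum_a\mu(a)v(a)$ and $|\mu|_1=\sum_a|\mu(a)|$. We set $C_v=\{v(\mu)\mid|\mu|_1\le1\}$ and define, for non-constant $v$ and $z\in\Hs$,
\[
|z|_v:=\sup_{0\ne u\in C_v}\frac{|\langle z,u\rangle|}{\|u\|^{2/p^*}},\qquad d_v(x,y):=|\nabla_{xy}v|_v .
\]
Then $d_v$ is a pseudo metric, which may take the value $\infty$ if $X$ is infinite. It scales as $d_{\alpha v}^p=\alpha^2d_v^p$ for $\alpha>0$. The definition and the Cauchy--Schwarz inequality give
\begin{align}
|\langle\nabla_{xy}v,v(\mu)\rangle|&\le d_v(x,y)\,\|v(\mu)\|^{1-\theta}\,|\mu|_1^{\theta},\label{e:lip}\\
|z|_v&\le\|z\|^{1-\theta}\sup_{a\in X}|\langle z,v(a)\rangle|^{\theta}.\label{e:interp}
\end{align}

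\begin{eg}\label{example}
(a) For $p=2$ we have $d_v(x,y)=\|\nabla_{xy}v\|$, because $\frac12\nabla_{xy}v\in C_v$.

(b) For $p=1$ we have $d_v(x,y)=\sup_a|\langle\nabla_{xy}v,v(a)\rangle|$. Suppose that $v$ is a configuration for which $\delta(x,y)=\|\nabla_{xy}v\|^2$ obeys the triangle inequality, as in the relaxation used in \cite{ARV09}. Then
\[
2|\langle\nabla_{xy}v,\nabla_{ac}v\rangle|=|\delta(y,a)-\delta(x,a)+\delta(x,c)-\delta(y,c)|\le2\delta(x,y),
\]
and averaging over $c$ shows $d_v\le\delta$.
\end{eg}

\section{Two-sided estimates for the spectral gap}\label{s:main}

We first define the constant $\si_p$ and state the results. Their core is an embedding theorem, Theorem~\ref{t:embed}, in which the graph plays no role. From it we derive Theorems~\ref{t:main} and~\ref{t:alg}. The last subsection contains the examples for Theorem~\ref{t:sharp}.

\subsection{The convex constant and results}
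We define
\[
\si_p:=\inf_{v\text{ configuration}}\frac{S_p(v)}{\Var(v)}\quad\text{with}\quad S_p(v):=\frac12\sum_{x\sim y}b(x,y)\,d_v(x,y)^p ,
\]
where the sum runs over ordered pairs. This is a convex problem in the kernel $K(x,y)=\langle v(x),v(y)\rangle$. Indeed, with $K\mu(x)=\sum_aK(x,a)\mu(a)$,
\[
d_v(x,y)^p=\sup_{|\mu|_1\le1}\frac{|K\mu(x)-K\mu(y)|^p}{\bigl(\sum_a\mu(a)K\mu(a)\bigr)^{p-1}},
\]
where $0/0=0$, and the function $(s,t)\mapsto|s|^p/t^{p-1}$ is convex. By scaling we may impose $\Var(v)=1$. This condition and the centering are linear in $K$.

\begin{thm}\label{t:main}
Let $p\in[1,2]$ and $H<\infty$. Then, for every graph $b$ over $X$,
\[
\frac1{24}\,\si_p\le\lm_p\le128\,\bigl(1+H^{1-p/2}\bigr)\,\si_p .
\]
\end{thm}

\begin{thm}\label{t:alg}
There is an absolute constant $C$ such that the following holds for each rational $p\in[1,2]$. Given a graph on $n$ vertices with rational $b$ and $m$, a deterministic polynomial time algorithm finds a non-constant function $f$ with
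\[
\lm_p\le R_p(f)\le C\,\bigl(1+H^{1-p/2}\bigr)\,\lm_p\le C\,\bigl(1+(\log n)^{1-p/2}\bigr)\,\lm_p .
\]
\end{thm}

\begin{thm}\label{t:sharp}
There is an absolute constant $c>0$ such that for every $p\in[1,2)$ there are connected graphs with an arbitrarily large number $n$ of vertices and
\[
\lm_p\ge c\left(\frac{\log n}{(\log\log n)^2}\right)^{1-p/2}\si_p .
\]
\end{thm}

\begin{rem}
By Example~\ref{example}.(a) we have $\si_2=\lm_2$. By Example~\ref{example}.(b), $\si_1$ is at most the infimum of $\En_2(v)/\Var(v)$ over the configurations whose squared distances obey the triangle inequality. Hence, the case $p=1$ of Theorem~\ref{t:main} contains the bound $O(\sqrt{\log n})$ of \cite{ARV09} on the integrality gap of that relaxation.
\end{rem}

\subsection{A general embedding theorem}

\begin{thm}\label{t:embed}
Let $H<\infty$ and let $v:X\to\Hs$ satisfy $0<\Var(v)<\infty$. Then there is $F:X\to\Hs$ with $\Var(F)=\frac14\Var(v)$ and
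\[
\|\nabla_{xy}F\|\le\ell(x,y):=\min\Bigl\{\|\nabla_{xy}v\|,\ \Bigl(\frac H{\Var(v)}\Bigr)^{\theta/2}d_v(x,y)\Bigr\},\qquad x,y\in X.
\]
\end{thm}

The proof uses the linear heat flow on an auxiliary graph. Let $X$ be finite and let $w$ be a connected graph over $X$. For scalar or $\Hs$-valued functions put
\[
Q(f,g)=\frac12\sum_{x,y}w(x,y)\langle\nabla_{xy}f,\nabla_{xy}g\rangle,\qquad Lf(x)=\frac1{m(x)}\sum_yw(x,y)\nabla_{xy}f .
\]
The operator $L$ is self-adjoint on $\ell^2(X,m)$ with form $Q$. Let $P_t=e^{-tL}$ and $k_t(x,a)=(P_t1_{\{a\}})(x)$. For $t>0$ each $k_t(x,\cdot)$ is a strictly positive probability vector.

\begin{lemma}[Dissipation]\label{l:diss}
For $v:X\to\Hs$ let
\[
A_t(x,y)=\|\nabla_{xy}P_tv\|,\qquad B_t(x,y)=|k_t(x,\cdot)-k_t(y,\cdot)|_1 .
\]
Then,
\[
\int_0^\infty\frac12\sum_{x,y}wA_t^2\,dt=\frac12\Var(v),\qquad\int_0^\infty\frac12\sum_{x,y}wB_t^2\,dt\le H .
\]
\end{lemma}

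\begin{proof}
The identity follows from $\frac d{dt}\Var(P_tv)=-2Q(P_tv,P_tv)$ and $\Var(P_tv)\to0$. For the inequality consider
\[
I(t)=\sum_{x,a}m(x)k_t(x,a)\log\frac{k_t(x,a)}{m(a)} .
\]
This is an average of relative entropies, so $I\ge0$. It is continuous on $[0,\infty)$ and $I(0)=H$. For $t>0$,
\begin{align*}
-I'(t)&=\sum_aQ\bigl(k_t(\cdot,a),\log k_t(\cdot,a)\bigr)\\
&=\frac12\sum_{x,y}w(x,y)\sum_a\bigl(k_t(x,a)-k_t(y,a)\bigr)\log\frac{k_t(x,a)}{k_t(y,a)} .
\end{align*}
The inner sum is the sum of the two relative entropies between $k_t(x,\cdot)$ and $k_t(y,\cdot)$. By Pinsker's inequality each of them is at least $B_t(x,y)^2/2$. Integration over $t$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:embed}]
Let first $X$ be finite. The statement is invariant under scaling of $v$, so let $\Var(v)=1$. Suppose that no such $F$ exists. In the space of symmetric matrices with zero diagonal, the set
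\[
\mathcal S=\bigl\{(\|\nabla_{xy}F\|^2)_{x,y}\mid F:X\to\Hs,\ \Var(F)=\tfrac14\bigr\}
\]
is convex and compact. By assumption it is disjoint from the closed convex set $\mathcal T=\{\delta\mid\delta\le\ell^2\text{ entrywise}\}$. So, there is a symmetric $w$ with zero diagonal such that
\[
\sup_{\delta\in\mathcal T}\frac12\sum_{x,y}w\delta<\min_{\delta\in\mathcal S}\frac12\sum_{x,y}w\delta .
\]
As the supremum is finite, $w\ge0$, and the supremum equals $V:=\frac12\sum w\ell^2\ge0$. We scale $w$ such that the minimum equals $1/4$. Then,
\begin{equation}\label{e:dual}
V<\tfrac14\qquad\text{and}\qquad Q(f,f)\ge\Var(f)\quad\text{for all }f:X\to\R .
\end{equation}
In particular, $w$ is connected and all non-zero eigenvalues of $L$ are at least $1$. The spectral theorem, applied to the coordinates of $v$, yields
\begin{equation}\label{e:gap}
\int_0^1Q(v,P_tv)\,dt=\sum_xm(x)\langle v(x),v(x)-P_1v(x)\rangle\ge1-e^{-1}.
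\end{equation}

We now estimate the integrand from above. Fix $x,y,t$ and drop them from the notation for $A,B$ and $\ell$. We have $\nabla_{xy}P_tv=v(\mu)$ for $\mu=k_t(x,\cdot)-k_t(y,\cdot)$. Thus, the Cauchy--Schwarz inequality and \eqref{e:lip} bound $\langle\nabla_{xy}v,\nabla_{xy}P_tv\rangle$ by each of the numbers
\[
\|\nabla_{xy}v\|\,A\qquad\text{and}\qquad H^{\theta/2}d_v(x,y)\,A^{1-\theta}\bigl(B/\sqrt H\bigr)^{\theta}.
\]
Both $A$ and $A^{1-\theta}(B/\sqrt H)^\theta$ are at most $(A^2+B^2/H)^{1/2}$. Therefore,
\[
\langle\nabla_{xy}v,\nabla_{xy}P_tv\rangle\le\ell\,\bigl(A^2+B^2/H\bigr)^{1/2}.
\]
We multiply by $w/2$, sum over $x,y$ and integrate over $t\in[0,1]$. By \eqref{e:gap}, the Cauchy--Schwarz inequality and Lemma~\ref{l:diss},
\[
(1-e^{-1})^2\le V\int_0^1\frac12\sum_{x,y}w\Bigl(A_t^2+\frac{B_t^2}H\Bigr)dt\le\frac32V .
\]
Since $(1-e^{-1})^2>0.39>3/8$, this contradicts \eqref{e:dual}.

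Let now $X$ be infinite. Exhaust $X$ by finite sets $X_j$ which contain a fixed vertex $o$, and let $m_j$ be the normalized restriction of $m$ to $X_j$. The entropy of $m_j$ tends to $H$ and the variance of $v$ with respect to $m_j$ tends to $\Var(v)$. Restricting $v$ to $X_j$ does not increase $d_v$. For large $j$ the finite case gives maps $F_j$ on $X_j$, which we translate so that $F_j(o)=0$. Then $\|F_j(x)\|\le\|\nabla_{xo}v\|$. Along a subsequence the kernels $\langle F_j(x),F_j(y)\rangle$ converge pointwise. The limit is positive semidefinite, so it is the kernel of a map $F:X\to\Hs$, and $\|\nabla_{xy}F\|\le\ell(x,y)$. Finally, $\Var(F)=\Var(v)/4$ by dominated convergence with the majorant $\|\nabla_{xy}v\|^2$.
\end{proof}

\subsection{Proof of the main results}
We begin with the first inequality of Theorem~\ref{t:main}. It rests on Maz'ya's dyadic truncation, cf.\ \cite{BCLS95}.

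\begin{lemma}\label{l:relax}
Let $f\in\ell^p(X,m)$ be non-constant.
\begin{enumerate}
\item[(a)] Let $\gamma$ be a median of $f$. Then one of the functions $g=(f-\gamma)_\pm$ satisfies $g\ne0$, $m(\operatorname{supp}g)\le1/2$ and $\En_p(g)\le R_p(f)\|g\|_p^p$.
\item[(b)] There is a configuration $v$ with $S_p(v)\le24\,R_p(f)\Var(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The energies of the two functions add up to at most $\En_p(f)$, and the $p$-th powers of their norms add up to at least $D_p(f)$.

(b) With $g$ from (a), let $g_k=\min\{(2^{-k}g-1)_+,1\}$ for $k\in\Z$, and let $\bar g_k$ be the mean of $g_k$. Define $v:X\to\ell^2(\Z)$ by
\[
v(x)=\bigl(2^{kp/2}(g_k(x)-\bar g_k)\bigr)_{k\in\Z}.
\]
We have $g_k(x)=0$ if $2^k\ge g(x)$ and $g_k(x)=1$ if $2^{k+1}\le g(x)$. Summing geometric series and using $4^p-2^p\le12$, we get
\[
\frac{g(x)^p}{12}\le\sum_k2^{kp}g_k(x)^2\le2g(x)^p .
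\]
Furthermore, $\bar g_k^2\le\frac12\|g_k\|_2^2$ since $m(\operatorname{supp}g_k)\le1/2$. Hence, $v$ is a configuration and $\Var(v)\ge\|g\|_p^p/24$.

Every $u\in C_v$ has the form $u=(2^{kp/2}\varphi_k)_k$ with $|\varphi_k|\le1$. As $p^*\ge2$, H\"older's inequality gives
\[
|\langle\nabla_{xy}v,u\rangle|\le\sum_k2^{kp}|\nabla_{xy}g_k||\varphi_k|\le\Bigl(\sum_k2^{kp}|\nabla_{xy}g_k|^p\Bigr)^{1/p}\Bigl(\sum_k2^{kp}\varphi_k^2\Bigr)^{1/p^*}.
\]
The last factor is $\|u\|^{2/p^*}$. The first one is at most $\sum_k2^k|\nabla_{xy}g_k|$. This sum equals $|\nabla_{xy}g|$, because $g=\sum_k2^kg_k$ and each $g_k$ is a non-decreasing function of $g$. So, $d_v(x,y)\le|\nabla_{xy}g|$ and $S_p(v)\le\En_p(g)$.
\end{proof}

To return from vectors to real functions we use random signs. Let $\eps=(\eps_j)$ be uniform signs which are independent or, if there are finitely many, four-wise independent. For $z\in\ell^2$ the sum $\langle\eps,z\rangle=\sum_j\eps_jz_j$ has second moment $\|z\|^2$ and fourth moment at most $3\|z\|^4$. By H\"older's inequality,
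\begin{equation}\label{e:khin}
3^{-1/2}\|z\|^p\le\E_\eps|\langle\eps,z\rangle|^p\le\|z\|^p .
\end{equation}
In dimension $k$, four-wise independent signs can be realized as a uniformly chosen entry of an explicit list of at most $(2k)^4$ sign vectors. One evaluates all polynomials of degree at most three over a binary field at $k$ points and keeps one bit of each value, cf.\ \cite{ABI86}.

\begin{lemma}[Rounding]\label{l:round}
Let $v$ be a configuration with $\Var(v)=1$. Let $F:X\to\ell^2$ satisfy $\Var(F)\ge1/4$ and $\|\nabla_{xy}F\|\le\|\nabla_{xy}v\|$ for all $x,y$. Put
\[
N(x)=\|v(x)\|^{2/p},\qquad f_\eps(x)=\langle\eps,F(x)\rangle .
\]
If $\Lambda\ge0$ is such that $\Lambda D_p(f)\le\En_p(f)$ holds for $f=N$ and for almost every $f=f_\eps$, then
\[
\Lambda\le128\,\bigl(S_p(v)+\En_p(F)\bigr).
\]
\end{lemma}

\begin{proof}
Note that $\|N\|_p=1$ and that $f_\eps\in\ell^2(X,m)\subseteq\ell^p(X,m)$ almost surely.

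Let $s=\|v(x)\|>t=\|v(y)\|$. The choice $u=v(x)$ in the definition of $d_v$ gives $d_v(x,y)\ge(s^2-st)/s^{1-\theta}=s^\theta(s-t)$. By the mean value theorem, $s^{2/p}-t^{2/p}\le\frac2ps^\theta(s-t)$. Using $(2/p)^p\le2$ and \eqref{e:khin}, we obtain
\begin{equation}\label{e:energies}
\En_p(N)\le2S_p(v),\qquad\E_\eps\En_p(f_\eps)\le\En_p(F).
\end{equation}

Next, let $\gamma$ attain the minimum in $D_p(N)$. Then $|\gamma|\le2$. If $\|v(x)\|>4$, then $N(x)>4$ and so $\|v(x)\|^2=N(x)^p\le4|N(x)-\gamma|^p$. If $\|\nabla_{xy}F\|>8$, then the larger of $\|v(x)\|$ and $\|v(y)\|$ is at least $\frac12\|\nabla_{xy}F\|>4$. Consequently, for all $x,y$,
\[
\|\nabla_{xy}F\|^2\le8\|\nabla_{xy}F\|^p+16|N(x)-\gamma|^p+16|N(y)-\gamma|^p .
\]
We average over $x,y$ and use \eqref{e:khin} together with $\E_{x,y}|\nabla_{xy}f|^p\le4D_p(f)$. This gives
\begin{equation}\label{e:spread}
\frac12\le32\sqrt3\;\E_\eps D_p(f_\eps)+32D_p(N).
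\end{equation}
Multiplying by $2\Lambda$ and inserting \eqref{e:energies} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemma~\ref{l:relax}.(b) gives $\si_p\le24\lm_p$. Conversely, let $v$ be a configuration with $\Var(v)=1$. The map $F$ of Theorem~\ref{t:embed} satisfies the assumptions of Lemma~\ref{l:round}, and $\En_p(F)\le H^{p\theta/2}S_p(v)$. With $\Lambda=\lm_p$ we obtain
\[
\lm_p\le128\,\bigl(1+H^{1-p/2}\bigr)S_p(v).
\]
It remains to take the infimum over $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:alg}]
If the graph is disconnected, we output the indicator function of a component. Otherwise, $\lm_p\ge b_{\min}/n^2$, where $b_{\min}$ is the smallest positive weight. Indeed, a function of oscillation $1$ changes by at least $1/n$ along some edge. Let $m_{\min}=\min m$ and let $J\in\N$ be minimal with $2^{-J}\sum_{x,y}b(x,y)\le m_{\min}b_{\min}/n^2$. Then $J$ is polynomial in the input length. The algorithm has three steps.

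First, we solve the semidefinite program of Lemma~\ref{l:sdp} in the appendix. It yields a configuration $v$ with $\Var(v)=1$ and, for $x\sim y$, numbers $\rho(x,y)\ge d_v(x,y)$ such that
\[
\frac12\sum_{x\sim y}b(x,y)\rho(x,y)^p\le8\si_p+\frac{b_{\min}}{n^2}\le193\,\lm_p .
\]

Secondly, we find $F:X\to\R^n$ with $\Var(F)\ge1/4$ such that $\|\nabla_{xy}F\|^2\le\|\nabla_{xy}v\|^2$ for all $x,y$ and $\|\nabla_{xy}F\|^2\le H^\theta\rho(x,y)^2$ for $x\sim y$. These conditions are linear in the Gram matrix of $F$, and they can be met by Theorem~\ref{t:embed}.

Thirdly, we let $\eps$ run through a list of at most $(2n)^4$ four-wise independent sign vectors. Among the non-constant ones of the functions $N$ and $f_\eps$ we output one with the least Rayleigh quotient $\Lambda$. Such a function exists by \eqref{e:spread}. Lemma~\ref{l:round} gives $\Lambda\le128\cdot193\,(1+H^{1-p/2})\lm_p$.

Finite precision affects only the absolute constant, see Remark~\ref{r:precision}.
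\end{proof}

\subsection{Optimality of the exponent}
Our examples discretize Gaussian space. The heavy edges point in only polynomially many directions, to all of which a typical point is almost orthogonal. The same idea, combined with the Maurey--Pisier inequality, underlies the integrality gap for sparsest cut in \cite{OAI26b}. Our task is simpler, as we need no triangle inequality for squared distances.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Let $k$ be large. We write $|\cdot|$ for the Euclidean norm of $\R^k$ and $C$ for absolute constants. Let $Z$ be a list of at most $(2k)^4$ four-wise independent sign vectors, each divided by $\sqrt k$. Put $r=1+7\sqrt{\log k}$ and
\[
X=\bigl\{a\in k^{-2}\Z^k\;\big|\;|a|\le2\sqrt k\text{ and }|\langle a,z\rangle|\le r\text{ for all }z\in Z\bigr\}.
\]
Then $k^2\le n\le k^{3k}$. For $x\in\R^k$ let $\Phi(x)$ be the nearest point of $k^{-2}\Z^k$ if this point lies in $X$, and let $\Phi(x)=0$ otherwise. Let $\xi,\zeta$ be independent standard Gaussian vectors in $\R^k$, and let $m$ be the law of $\Phi(\xi)$.

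The nearest lattice point to $\xi$ is within distance $k^{-3/2}$. It lies in $X$ unless $|\xi|>\frac32\sqrt k$ or $|\langle\xi,z\rangle|>r-1$ for some $z\in Z$. This has probability at most $e^{-k/8}+2(2k)^4k^{-24}\le k^{-16}$. Hence,
\begin{equation}\label{e:err}
\E|\xi-\Phi(\xi)|^4\le k^{-6}+(\E|\xi|^8)^{1/2}k^{-8}\le Ck^{-6}.
\end{equation}

Let $\delta=1/k$. Let $g$ be a standard Gaussian variable and $z$ a uniform entry of $Z$, independent of each other and of $\xi,\zeta$. The vectors
\[
\xi'=\xi\cos\delta+\zeta\sin\delta,\qquad\xi^z=\xi+\bigl((\cos\delta-1)\langle\xi,z\rangle+g\sin\delta\bigr)z
\]
are again standard Gaussian. We choose the symmetric weights $b$ such that, for all $f:X\to\R$ and $h=f\circ\Phi$,
\[
\En_p(f)=\E|h(\xi)-h(\xi')|^p+k^{3p/2}\,\E\bigl[|g|^p|h(\xi)-h(\xi^z)|^p\bigr].
\]
That is, off the diagonal $b/2$ is the symmetrization of the law of $(\Phi(\xi),\Phi(\xi'))$ plus the law of $(\Phi(\xi),\Phi(\xi^z))$ weighted by $k^{3p/2}|g|^p$.

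\emph{Lower bound on $\lm_p$.} The function $Ph(x)=\E h(x\cos\delta+\zeta\sin\delta)$ is smooth. For a fixed unit vector $z$, differentiating the Gaussian density gives
\[
\partial_zPh(\xi)=\cot\delta\;\E_\zeta\bigl[\langle\zeta,z\rangle h(\xi')\bigr].
\]
Let $\hat\xi$ agree with $\xi$ in direction $z$ and with $\xi'$ on $z^\perp$. Then $\hat\xi$ is standard Gaussian, and $\langle\zeta,z\rangle$ is independent of $(\xi,\hat\xi)$. So, we may replace $h(\xi')$ by $h(\xi')-h(\hat\xi)$ in the last formula. The triple $(\hat\xi,\langle\zeta,z\rangle,\xi')$ has the same law as $(\xi,g,\xi^z)$. Jensen's inequality and $\cot\delta\le k$ therefore yield
\[
\E|\partial_zPh(\xi)|^p\le k^p\,\E\bigl[|g|^p|h(\xi)-h(\xi^z)|^p\bigr].
\]
Averaging over $z\in Z$ and using \eqref{e:khin}, we find $\E|\operatorname{grad}Ph(\xi)|^p\le\sqrt3\,\En_p(f)$. The Maurey--Pisier inequality \cite[Theorem~2.2]{Pis86} states that
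\[
\E|\psi(\xi)-\E\psi(\xi)|^p\le(\pi/2)^p\,\E|\langle\operatorname{grad}\psi(\xi),\zeta\rangle|^p
\]
for smooth Lipschitz functions $\psi$. For $p\le2$ the last expectation is at most $\E|\operatorname{grad}\psi(\xi)|^p$. We apply this to $\psi=Ph$. Since also $\E|h(\xi)-Ph(\xi)|^p\le\E|h(\xi)-h(\xi')|^p\le\En_p(f)$, we obtain
\[
D_p(f)^{1/p}\le\Bigl(1+\frac\pi2\sqrt3\Bigr)\En_p(f)^{1/p}\le4\,\En_p(f)^{1/p}.
\]
Thus, $\lm_p\ge1/16$, and in particular the graph is connected.

\emph{Upper bound on $\si_p$.} Let $v(a)=a$. This is a configuration because $\Phi$ is odd almost everywhere, and $\Var(v)\ge k/2$ by \eqref{e:err}. By \eqref{e:interp}, the seminorm $|\cdot|_v$ satisfies $|y|_v\le2\sqrt k\,|y|$ for $y\in\R^k$ and $|z|_v\le r^\theta$ for $z\in Z$. It follows that
\[
\E|\xi-\Phi(\xi)|_v^4\le Ck^{-4},\qquad\E|\xi-\xi'|_v^2\le4k\cdot k\delta^2=4,
\]
and $|\xi-\xi^z|_v\le k^{-1}r^\theta(|\langle\xi,z\rangle|+|g|)$. The triangle inequality and H\"older's inequality now give
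\[
\E\,d_v(\Phi(\xi),\Phi(\xi'))^p\le C,\qquad\E\bigl[|g|^pd_v(\Phi(\xi),\Phi(\xi^z))^p\bigr]\le Ck^{-p}r^{2-p}.
\]
Hence, $S_p(v)\le Ck^{p/2}r^{2-p}$ and $\si_p\le C(k^{-1}\log k)^{1-p/2}$.

Finally, $k^2\le n\le k^{3k}$ implies $\log n/(\log\log n)^2\le3k/\log k$ for large $k$, which proves the theorem.
\end{proof}

\section{Hardness of approximation}\label{s:hard}

In this section $X$ is finite and $b,m$ are rational. We show that the passage from $p=2$ to any smaller exponent makes the spectral gap intractable.

\begin{thm}\label{t:hard}
Let $1<p<2$.
\begin{enumerate}
\item[(a)] There is $\eps_p>0$ such that it is NP-hard to approximate $\lm_p$ within the factor $1+\eps_p$.
\item[(b)] Assume the Small-Set Expansion Hypothesis of \cite{RS10} and $\mathrm P\ne\mathrm{NP}$. Then, for no constant $C$ is there a polynomial time algorithm which always finds $f$ with $R_p(f)\le C\lm_p$.
\end{enumerate}
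\end{thm}

We use two results on cuts. The first one is due to OpenAI \cite{OAI26a}, and we quote it in the form given by Bonnet. Both sources are recent preprints, and only part (a) depends on them.

\begin{lemma}[Lemma~3 in \cite{Bon26}]\label{l:bonnet}
Let $\eta=1/40000$. For every integer $h\ge1$ there are a constant $w_0$ and a polynomial time reduction which maps a 3-CNF formula to a graph $w$ with rational weights of total sum at most $w_0$ over a set $Y$ of $\nu\ge2$ vertices, with the following properties. If the formula is satisfiable, then $|\partial W|_w\le1$ for some $W$ with $\eta\nu\le\#W\le(1-\eta)\nu$. Otherwise, $|\partial W|_w\ge h\,\#W(\nu-\#W)/\nu^2$ for all $W\subseteq Y$.
\end{lemma}

\begin{lemma}[Corollary~3.6 in the full version of \cite{RST12}]\label{l:rst}
Assume the Small-Set Expansion Hypothesis. There is $c>0$ such that, for arbitrarily small $\eps>0$, it is NP-hard to distinguish the following cases for graphs with $\sum_yb(x,y)\le m(x)$ for all $x$:
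\begin{enumerate}
\item[(i)] $|\partial W|_b\le\eps$ for some $W$ with $m(W)=1/2$;
\item[(ii)] $|\partial W|_b\ge c\sqrt\eps$ for all $W$ with $1/10<m(W)\le1/2$.
\end{enumerate}
\end{lemma}

For part (a) we add a complete graph. The next lemma shows that this forces almost minimizers to be close to balanced sign functions.

\begin{lemma}\label{l:stable}
Let $1<p<2$ and $D_p(f)=\|f\|_p^p=1$. Then,
\[
\Delta(f):=\tfrac12\E_{x,y}|\nabla_{xy}f|^p-2^{p-2}\ge0 .
\]
Moreover, let $W=\{f\ge0\}$ and $s=1_W-1_{X\setminus W}$. For every $\alpha>0$ there is $\beta>0$, depending only on $\alpha$ and $p$, such that $\Delta(f)\le\beta$ implies $\|f-s\|_p\le\alpha$ and $|m(W)-1/2|\le\alpha$.
\end{lemma}

\begin{proof}
Let $\phi(t)=|t|^{p-1}\operatorname{sign}t$. Since $\gamma=0$ attains the minimum in $D_p(f)$, we have $\sum m\,\phi(f)=0$. The function $t^{p-1}$ is subadditive and strictly concave on $[0,\infty)$. Therefore,
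\begin{equation}\label{e:holder}
|\phi(t)-\phi(t')|\le2^{2-p}|t-t'|^{p-1},
\end{equation}
with equality only if $|t|=|t'|$. So, the continuous $p$-homogeneous function
\[
\Psi(t,t')=|t-t'|^p-2^{p-2}(t-t')(\phi(t)-\phi(t'))
\]
is non-negative and vanishes only if $|t|=|t'|$. Expanding the product shows $\Delta(f)=\frac12\E_{x,y}\Psi(f(x),f(y))$, which proves the first claim.

By compactness of the unit circle and homogeneity, for each $\omega>0$ there is $C_\omega$ with $\bigl||t|-|t'|\bigr|^p\le\omega(|t|^p+|t'|^p)+C_\omega\Psi(t,t')$ for all $t,t'$. With Jensen's inequality we get
\[
\bigl\||f|-\|f\|_1\bigr\|_p^p\le2\omega+2C_\omega\Delta(f).
\]
As $\|f\|_p=1$, the triangle inequality gives $\|f-s\|_p=\||f|-1\|_p\le2\bigl\||f|-\|f\|_1\bigr\|_p$. So, $\|f-s\|_p$ tends to zero with $\Delta(f)$, uniformly in $f$ and $m$. Finally, by \eqref{e:holder},
\[
|2m(W)-1|=\Bigl|\sum m\,(\phi(s)-\phi(f))\Bigr|\le2\|f-s\|_p^{p-1}.\qedhere
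\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hard}]
(a) Apply Lemma~\ref{l:bonnet} with $h=16/\eta$, taking $w_0$ to be a positive integer. Give $x\in Y$ the mass
\[
m_0(x)=\frac1\nu+\frac\eta{8w_0}\sum_yw(x,y).
\]
The second terms add up to at most $\eta/4$. For a small $\tau>0$, let $X$ consist of $Y$ and $\lceil1/\tau\rceil$ isolated vertices which share the mass $1-\eta$ equally. Then $M=m_0(X)$ lies in $[2-\eta,2-3\eta/4]$. Put $m=m_0/M$. We have $\sum_yw(x,y)\le\Gamma m(x)$ with $\Gamma=16w_0/\eta$. For a small rational $\kappa>0$ let
\[
b(x,y)=m(x)m(y)+\kappa\,w(x,y),\qquad x\ne y .
\]
We denote the $p$-energy of $w$ by $\En_p^w$.

Suppose that the formula is not satisfiable. If $|m(W)-1/2|\le\eta/16$, then both $W$ and its complement have $m_0$-mass at most $1-\eta/4$. So, each contains at least $\eta\nu/4$ vertices of $Y$, and $|\partial W|_w\ge h\eta/8=2$. We claim that
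\[
\lm_p\ge2^{p-2}(1+6\kappa)
\]
if $\kappa$ is small in terms of $p$, $\eta$ and $\Gamma$. Otherwise, there is $f$ with $D_p(f)=\|f\|_p^p=1$ and $\Delta(f)+\kappa\En_p^w(f)\le\frac32\,2^p\kappa$. Thus, $\Delta(f)\le6\kappa$ and $\En_p^w(f)\le\frac32\,2^p$. Given $\alpha\le\eta/16$, Lemma~\ref{l:stable} applies for small $\kappa$, and the function $s$ satisfies $\En_p^w(s)=2^p|\partial W|_w\ge2\cdot2^p$. On the other hand, $\En^w_p(f-s)\le2^{p-1}\Gamma\alpha^p$, so that
\[
\En_p^w(s)^{1/p}\le2\,(3/2)^{1/p}+(2^{p-1}\Gamma)^{1/p}\alpha .
\]
For small $\alpha$ this is a contradiction, and the claim follows. We fix such a $\kappa$. It does not depend on $\tau$.

Suppose that the formula is satisfiable. Each side of the cut from Lemma~\ref{l:bonnet} has $m_0$-mass at most $1-3\eta/4<M/2$. Distributing the isolated vertices, we find $W$ with $|m(W)-1/2|\le\tau$ and $|\partial W|_w\le1$. The function $s=1_W-1_{X\setminus W}$ has $\En_p(s)\le2^{p-2}(1+4\kappa)$ and $D_p(s)\ge1-2\tau$. So, $\lm_p\le2^{p-2}(1+5\kappa)$ once $\tau$ is small in terms of $\kappa$. The two cases differ by a fixed factor larger than one.

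(b) Suppose that such an algorithm exists, and consider an instance of Lemma~\ref{l:rst}. We remove sparse sets repeatedly, as in \cite{LR99}. Start with $U=\emptyset$. As long as $m(U)\le1/10$, run the algorithm on the graph induced on $Y=X\setminus U$ with the restricted measure. Pass from its output to the function $g$ of Lemma~\ref{l:relax}.(a), which satisfies $m(\operatorname{supp}g)\le m(Y)/2$. Add to $U$ a non-empty level set $A=\{g>t\}$, $t\ge0$, which minimizes the quotient $q=|\partial A|_b/m(A)$, the boundary being taken inside $Y$.

In case (i), both $W$ and its complement meet $Y$ in mass at least $2/5$. The test function $1_W$ shows that the induced graph has spectral gap at most $5\eps$. Hence, $\En_p(g)\le5C\eps\|g\|_p^p$ on $Y$. The co-area formula, H\"older's inequality and $\sum_yb(x,y)\le m(x)$ give
\[
q\,\|g\|_p^p\le\frac12\sum_{x,y\in Y}b(x,y)|g(x)^p-g(y)^p|\le p\,\En_p(g)^{1/p}\|g\|_p^{p-1}.
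\]
So, $q\le2(5C\eps)^{1/p}$ in every round. After at most $n$ rounds we have $1/10<m(U)\le11/20$ and $|\partial U|_b\le2(5C\eps)^{1/p}$. Since $p<2$, this is less than $c\sqrt\eps$ for small $\eps$. In case (ii) no such set $U$ exists. The procedure thus distinguishes the two cases in polynomial time.
\end{proof}

\section{Appendix}

Let $X$ be finite, $J\in\N$ and $T=\{2,1,\frac12,\dots,2^{-J}\}$. The unknowns of our program are vectors $v(a)$ for $a\in X$, vectors $s_t(x,y)$ for $x\sim y$ and $t\in T$, and numbers $c(x,y)$ for $x\sim y$. We minimize $\frac12\sum_{x\sim y}b(x,y)c(x,y)$ subject to
\[
\Bigl\|\sum_am(a)v(a)\Bigr\|^2=0,\qquad\sum_am(a)\|v(a)\|^2=1,
\]
and, for all $x\sim y$, $t\in T$ and $a\in X$,
\begin{equation}\label{e:sdp}
\frac{\|s_t(x,y)\|^2}{2t}+\bigl|\langle\nabla_{xy}v-s_t(x,y),v(a)\rangle\bigr|\le t^{1-p}c(x,y).
\end{equation}
Each condition \eqref{e:sdp} is a pair of linear inequalities in $c$ and the Gram matrix of the vectors. So, this is a semidefinite program of size polynomial in $n$ and $J$.

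\begin{lemma}\label{l:sdp}
The optimal value of this program is at most $2\si_p$. Every feasible point satisfies
\[
d_v(x,y)^p\le\rho(x,y)^p:=4c(x,y)+\frac{2^{1-J}}{m_{\min}},\qquad x\sim y .
\]
\end{lemma}

\begin{proof}
Let $v$ be a configuration with $\Var(v)=1$. Fix $x\sim y$, put $z=\nabla_{xy}v$ and $d=d_v(x,y)$, and let
\[
G(t)=\max_{u\in C_v}\Bigl(\langle z,u\rangle-\frac t2\|u\|^2\Bigr)\ge0,\qquad t>0 .
\]
We claim that
\begin{equation}\label{e:K}
G(t)=\min_{s\in\Hs}\Bigl(\frac{\|s\|^2}{2t}+\max_a|\langle z-s,v(a)\rangle|\Bigr).
\end{equation}
The inequality ``$\le$'' follows from $\langle s,u\rangle\le\|s\|^2/(2t)+t\|u\|^2/2$. For the converse, let $u_0$ be a maximizer and $s=tu_0$. The first order condition reads $\langle z-s,u\rangle\le\langle z-s,u_0\rangle$ for all $u\in C_v$. So, the expression in \eqref{e:K} is at most $\frac t2\|u_0\|^2+\langle z-s,u_0\rangle=G(t)$. By \eqref{e:K}, vectors $s_t(x,y)$ satisfying \eqref{e:sdp} exist if and only if $t^{p-1}G(t)\le c(x,y)$ for all $t\in T$.

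If $G(t)>0$, then $G(t)\le\langle z,u_0\rangle$ and $t\le2\langle z,u_0\rangle/\|u_0\|^2$. Hence,
\[
t^{p-1}G(t)\le2\,\frac{\langle z,u_0\rangle^p}{\|u_0\|^{2p-2}}\le2d^p .
\]
Thus, $c=2d_v^p$ is feasible, which proves the first statement.

For the second one, write $c=c(x,y)$ and $t_0=2^{-J}$. If $t\ge2$, then $z/t\in C_v$, so $t^{p-1}G(t)=t^{p-2}\|z\|^2/2$ is non-increasing in $t$. If $t<t_0$, then $G(t)\le G(t_0)+t_0/(2m_{\min})$, since $\|u\|^2\le1/m_{\min}$ on $C_v$. Therefore,
\[
t^{p-1}G(t)\le c+\frac{t_0}{2m_{\min}}\qquad\text{for all }t\in\{2^j\mid j\in\Z\}.
\]
Given $u\in C_v$ with $\alpha=\langle z,u\rangle>0$, choose such a $t$ with $\alpha/2<t\|u\|^2\le\alpha$. Then $G(t)\ge\alpha/2$ and so $t^{p-1}G(t)\ge\frac14\alpha^p/\|u\|^{2p-2}$. The supremum over $u$ gives $d^p\le4c+2t_0/m_{\min}$.
\end{proof}

\begin{rem}\label{r:precision}
The two programs in the proof of Theorem~\ref{t:alg} are solved approximately in the usual way. Their variables can be confined to a ball whose radius has polynomial bit length, because $\|v(a)\|^2\le1/m_{\min}$, one may take $s_t(x,y)\in2C_v$, and $F$ may be assumed to vanish at one vertex. We replace irrational coefficients by rational approximations and relax all constraints by $\delta>0$. The ellipsoid method \cite{GLS88} then finds a solution which is optimal up to $\delta$, in time polynomial in the input length and $\log(1/\delta)$. Recentering and rescaling $v$ restores the two equalities, and the remaining errors in \eqref{e:sdp} are absorbed by increasing $c$. The errors in the conditions on $F$ only change the numerical constants in \eqref{e:spread} and add a small term to $\En_p(F)$. Since $\lm_p\ge b_{\min}/n^2$, a polynomial choice of $\log(1/\delta)$ makes all additive errors smaller than $\lm_p$. Finally, $D_p(f)$ is the minimum of a convex function of one variable, so the Rayleigh quotients can be evaluated to any fixed relative accuracy.
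\end{rem}

\begin{thebibliography}{BDKY15}

\bibitem[ABI86]{ABI86} N.~Alon, L.~Babai, and A.~Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms} 7 (1986), 567--583.

\bibitem[AM85]{AM85} N.~Alon and V.~D. Milman. $\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators. \emph{J. Combin. Theory Ser. B} 38 (1985), 73--88.

\bibitem[Amg03]{Amg03} S.~Amghibech. Eigenvalues of the discrete $p$-Laplacian for graphs. \emph{Ars Combin.} 67 (2003), 283--302.

\bibitem[ARV09]{ARV09} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56 (2009), Article 5.

\bibitem[BCLS95]{BCLS95} D.~Bakry, T.~Coulhon, M.~Ledoux, and L.~Saloff-Coste. Sobolev inequalities in disguise. \emph{Indiana Univ. Math. J.} 44 (1995), 1033--1074.

\bibitem[BDKY15]{BDKY15} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43 (2015), 2332--2373.

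\bibitem[BH09]{BH09} T.~B\"uhler and M.~Hein. Spectral clustering based on the graph $p$-Laplacian. In \emph{Proc. 26th ICML} (2009), 81--88.

\bibitem[Bon26]{Bon26} \'E.~Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.

\bibitem[Che70]{Che70} J.~Cheeger. A lower bound for the smallest eigenvalue of the Laplacian. In \emph{Problems in Analysis}, Princeton Univ. Press (1970), 195--199.

\bibitem[Dod84]{Dod84} J.~Dodziuk. Difference equations, isoperimetric inequality and transience of certain random walks. \emph{Trans. Amer. Math. Soc.} 284 (1984), 787--794.

\bibitem[DTZ25]{DTZ25} P.~Deidda, F.~Tudisco, and D.~Zhang. Nonlinear spectral graph theory. arXiv:2504.03566, 2025.

\bibitem[EK10]{EK10} A.~Erschler and A.~Karlsson. Homomorphisms to $\R$ constructed from random walks. \emph{Ann. Inst. Fourier} 60 (2010), 2095--2113.

\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

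\bibitem[HB10]{HB10} M.~Hein and T.~B\"uhler. An inverse power method for nonlinear eigenproblems with applications in 1-spectral clustering and sparse PCA. In \emph{Adv. Neural Inf. Process. Syst.} 23 (2010).

\bibitem[KM16]{KM16} M.~Keller and D.~Mugnolo. General Cheeger inequalities for $p$-Laplacians on graphs. \emph{Nonlinear Anal.} 147 (2016), 80--95. arXiv:1509.06062.

\bibitem[LMN05]{LMN05} J.~R. Lee, M.~Mendel, and A.~Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. \emph{European J. Combin.} 26 (2005), 1180--1190.

\bibitem[LR99]{LR99} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM} 46 (1999), 787--832.

\bibitem[MP84]{MP84} M.~B. Marcus and G.~Pisier. Characterizations of almost surely continuous $p$-stable random Fourier series and strongly stationary processes. \emph{Acta Math.} 152 (1984), 245--301.

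\bibitem[Nao14]{Nao14} A.~Naor. Comparison of metric spectral gaps. \emph{Anal. Geom. Metr. Spaces} 2 (2014), 1--52.

\bibitem[OAI26a]{OAI26a} OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, github.com/openai/math, September 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, github.com/openai/math, September 2026.

\bibitem[Pis86]{Pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer (1986), 167--241.

\bibitem[RS10]{RS10} P.~Raghavendra and D.~Steurer. Graph expansion and the Unique Games Conjecture. In \emph{Proc. 42nd STOC} (2010), 755--764.

\bibitem[RST12]{RST12} P.~Raghavendra, D.~Steurer, and M.~Tulsiani. Reductions between expansion problems. In \emph{Proc. 27th CCC} (2012), 64--73.

\bibitem[SBXD06]{SBXD06} J.~Sun, S.~Boyd, L.~Xiao, and P.~Diaconis. The fastest mixing Markov process on a graph and a connection to a maximum variance unfolding problem. \emph{SIAM Rev.} 48 (2006), 681--699.

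\end{thebibliography}

\end{document}
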